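\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{cor1}{Corollary 1}
\newtheorem*{cor2}{Corollary 2}

\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\mfr}{\mathfrak{m}}
\newcommand{\ufr}{\mathfrak{u}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Aut}{Aut}
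\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\pdeg}{pdeg}

\title{Complete subvarieties of Newton strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be the closure of a Newton stratum, of a component of an Ekedahl--Oort stratum, or of a central leaf in the moduli space of $g$-dimensional principally polarized abelian varieties in characteristic $p$. We determine, for all $p$ and $g$, the largest dimension of a complete subvariety of $S$ through a very general point. When the generic $p$-rank is positive, it is $g-1$ plus the codimension of the leaves in $S$. We solve the same problem for every partial minimal compactification of $S$ obtained by bounding the toric rank. The main step is a bound for the degree of imperfection of fields generated by $p$-power torsion points.
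\end{abstract}

\maketitle

\section*{Introduction}

Let $\Acal_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ over $k=\overline{\FF}_p$. Hasse invariants show that many of its strata contain no complete curve. For instance, the ordinary locus of the minimal compactification is affine. Koskivirta and Wedhorn extended this to the $\mu$-ordinary locus of Shimura varieties of Hodge type (\cite{KW}), and the other Ekedahl--Oort strata are treated in \cite{GK}. The closures of the strata behave very differently. The locus $V_0$ of $p$-rank zero is complete of dimension $g(g-1)/2$ (\cite{Oo74}), and no complete subvariety of $\Acal_g$ is larger (\cite{vdG}).

In this article we determine how large a complete subvariety of a closed stratum can be if it passes through a very general point of that stratum.

Over $\mathbb{C}$, Keel and Sadun proved that the dimension $g(g-1)/2$ is not attained for $g\geq 3$ (\cite{KS}). Grushevsky, Mondello, Salvati Manni and Tsimerman then found the maximal dimension of a compact subvariety, and showed that through a very general point it is $g-1$ (\cite{GMST}). They intersect a compact subvariety with Hecke translates of $\Acal_1\times\Acal_{g-1}$, observe that the elliptic factor must be constant on each component, and conclude by the Ax--Schanuel theorem for Shimura varieties. We borrow the first two steps from them. Two things change in characteristic $p$. Isogenies have moduli, which contribute to the answer. Moreover, the intersections that occur may be inseparable, so they cannot be controlled on tangent spaces.

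We need some notation to state the results.

\subsection*{Leaves and generic subvarieties}
We fix a full symplectic level structure of level at least $3$ and prime to $p$, and omit it from the notation. For a symmetric Newton polygon $\xi$ with slopes $\lambda_1\leq\dots\leq\lambda_{2g}$, let $W_\xi\subset\Acal_g$ be the locally closed Newton stratum. It is partitioned into central leaves, on which the polarized $p$-divisible group is geometrically constant. All of them have dimension
\[
d(\xi)=\sum_{j=1}^g(g+1-j)(1-2\lambda_j).
\]
We say that an irreducible closed subvariety $S\subset \Acal_g$ with generic Newton polygon $\xi$ is \emph{foliated} if $S\cap W_\xi$ is a union of central leaves. In this case we put $i(S)=\dim S-d(\xi)$. This is the number of moduli of $S$ that come from isogenies. If $\xi$ is not supersingular, closures of Newton strata, of irreducible components of Ekedahl--Oort strata and of central leaves are foliated.

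Let $\kappa\supset k$ be an algebraically closed field. An irreducible subvariety $Z\subset S_\kappa$ is \emph{generic} if it lies in no proper closed subvariety of $S$ defined over $k$. For $\kappa$ uncountable, this means that $Z$ passes through a very general point of $S$.

Let $\Acal_g^*$ be the minimal compactification and $\partial_r\subset\Acal_g^*$ the closed locus of toric rank at least $r$. It has codimension
\[
c_r=g+(g-1)+\dots+(g-r+1).
\]
Denote by $m_r(S)$ the largest dimension of a generic subvariety of $S_\kappa$, for any $\kappa$, whose closure in $\Acal_g^*$ misses $\partial_r$. Thus $m_1(S)$ is the largest dimension of a complete subvariety of $S$ through a very general point.

\subsection*{Complete subvarieties}
If $r$ exceeds the generic $p$-rank of $S$, the closure of $S$ misses $\partial_r$, and so $m_r(S)=\dim S$. Our main result settles all other cases.

\begin{thm1}[Th.~\ref{main}]
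Let $S\subset\Acal_g$ be a foliated subvariety of generic $p$-rank $f$, and let $1\leq r\leq f$. Then
\[
m_r(S)=c_r-1+i(S).
\]
In particular, $m_1(S)=g-1+i(S)$ whenever $f>0$.
\end{thm1}

We also show that every subvariety attaining the bound is swept out by $i(S)$-dimensional families of mutually isogenous abelian varieties. For the locus $V_f$ of $p$-rank at most $f$, the theorem reads as follows (\S\ref{calc}).

\begin{cor1}
One has $m_1(V_f)=g$ for $1\leq f\leq g-2$. One has $m_1(V_f)=g-1$ for $f\geq \max(g-1,1)$.
\end{cor1}

So the answer is linear in $g$ on every $p$-rank stratum except $V_0$, where it is quadratic. On smaller strata it can be quadratic again, but it never exceeds about half of $\dim V_0$.

\begin{cor2}
The maximum of $m_1(S)$ over all foliated subvarieties $S\not\subset V_0$ is $\lfloor (g+1)^2/4\rfloor-1$. It is attained on the closure of the smallest Newton stratum of positive $p$-rank.
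\end{cor2}

These statements concern subvarieties that move in a foliated subvariety. We do not prove that the bound of Corollary~2 holds for every complete subvariety not contained in $V_0$. Our argument needs a dense set of points whose abelian variety has an ordinary factor, and we obtain this set from genericity.

\subsection*{Torsion points}
The $p$-degree of a field $L$ of characteristic $p$ is defined by $[L:L^p]=p^{\pdeg L}$. In place of the complex Ax--Schanuel theorem we use the following statement about the universal abelian variety $A$. For $g=1$ it recovers the classical fact that the $p$-power torsion of the generic elliptic curve generates a perfect field over the separable closure of the base.

\begin{thm2}[Th.~\ref{torsion}]
Let $C$ be a central leaf whose $p$-divisible group is completely slope divisible. Let $Z\subset C_\kappa$ be a generic subvariety and $L=\kappa(Z)^{\sep}$. Let $P_1,\dots,P_r\in T_pA(\overline L)$ be linearly independent over $\ZZ_p$, with $r\geq1$. Then
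\[
\pdeg L(P_1,\dots,P_r)\leq\max(\dim Z-c_r,\,0).
\]
\end{thm2}

For a single constant formal group, the relevant statement is Proposition~\ref{ax}. It follows the idea of Ax's theorem on analytic subgroups (\cite{Ax}): an invariant that is constant along a Zariski dense leaf is constant, and this produces a subgroup. Versions of Ax's theorem in characteristic $p$ were proved by Kowalski (\cite{Kow}), and products of tori and modular curves are studied in \cite{green}. For related work on formal subtori of the ordinary locus, see \cite{Jiang}.

On a general leaf the role of the Serre--Tate torus is played by a non-commutative group, studied by Caraiani--Scholze (\cite{CS}), Chai--Oort and D'Addezio--van Hoften (\cite{DvH}). The stabilizer of $P_1,\dots,P_r$ in this group is usually not normal. We therefore adjoin the torsion points one slope at a time. The point is to show that each of these infinite purely inseparable extensions destroys no more monodromy than it has to.

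The paper is organized as follows. In \S1 we collect facts about leaves. In \S2 we study torsors under Tate modules over imperfect fields. In \S3 we treat the automorphism group of a polarized $p$-divisible group and the monodromy of generic subvarieties. Theorem~2 is proved in \S4. Theorem~1 and its corollaries are proved in \S5.

\section{Leaves}

\subsection{The product structure}\label{product}
Fix a symmetric Newton polygon $\xi$ of $p$-rank $f\geq 1$. We use the following known results.

\begin{enumerate}[(1)]
\item The central leaves in $W_\xi$ are smooth and closed in $W_\xi$, of dimension $d(\xi)$ (\cite{Oo04}, \cite{Oo09}). The leaves and $W_\xi$ are irreducible. For a prime $\ell\neq p$ not dividing the level, the $\ell$-adic monodromy group of a leaf is $\Sp_{2g}(\ZZ_\ell)$ (\cite{Chai}, \cite{CO}).
\item There are irreducible varieties $D$ and $J$ and a finite surjective morphism $\Phi\colon D\times J\to W_\xi$ such that each $\Phi(D\times\{y\})$ is a central leaf, and $\Phi^*A$ is isogenous to the pullback of an abelian scheme on $D$ (\cite[Th.~5.3 and its proof]{Oo04}).
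\item Every prime-to-$p$ Hecke orbit is Zariski dense in its central leaf. This is the Hecke orbit theorem of Chai--Oort and D'Addezio--van Hoften. See the main theorem of \cite{DvH}, and the remarks following it for $p=2$.
\end{enumerate}

By (2), the foliated subvarieties with generic polygon $\xi$ are the closures $S$ of the sets $\Phi(D\times J')$, with $J'\subset J$ irreducible and closed. One then has $i(S)=\dim J'$.

\subsection{Toric rank}\label{toric}
Let $Y$ be an irreducible $\kappa$-variety with a morphism to $\Acal_g$. Let $t(Y)$ be the largest $r$ such that the closure of the image of $Y$ meets $\partial_r$. By the construction of $\Acal_g^*$ (\cite[V.2]{FC}), this is the largest toric rank of the semistable reduction of $A$ at a $\kappa((x))$-point of $Y$. Hence $t(Y)$ depends only on the isogeny class of the abelian scheme over $Y$.

Let $C\subset W_\xi$ be a leaf. For $j\leq f$, its polarized $p$-divisible group is the orthogonal sum of an ordinary group of dimension $j$ and a group of dimension $g-j$. The latter is unique up to isomorphism and defines a leaf $C_j\subset\Acal_{g-j}$. The formula for $d(\xi)$ gives
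\begin{equation}\label{dimCj}
\dim C_j=\dim C-c_j.
\end{equation}

\begin{lemma}\label{boundary}
Let $C^*$ be the closure of $C$ in $\Acal_g^*$. Then $\dim(C^*\cap\partial_r)\leq\dim C-c_r$ for $r\le f$, and $C^*\cap\partial_r$ is empty for $r>f$.
\end{lemma}

\begin{proof}
Let $x\in C^*$ have toric rank $j$. Choose a complete trait with generic point in $C$ and closed point $x$, over which $A$ is semistable. Let $B$ be the abelian part of the Raynaud extension, so that $x$ classifies the special fiber of $B$. Over the geometric generic point, $A[p^\infty]$ is the orthogonal sum of $B[p^\infty]$ and an ordinary group of dimension $j$. So $j\leq f$, and $x$ lies in the closure of $C_j$. Now use \eqref{dimCj}.
\end{proof}

\subsection{The slope filtration}\label{slope}
The stratum $W_\xi$ contains a leaf whose polarized $p$-divisible group $\XX$ is completely slope divisible, for example the leaf of the minimal $p$-divisible group. From now on $C$ denotes such a leaf. Write
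\[
\XX=\XX_0\oplus\XX_1\oplus\dots\oplus\XX_s,
\]
where the $\XX_a$ are isoclinic with strictly increasing slopes. Thus $\XX_0$ is \'etale of height $f$, the group $\XX_s$ is multiplicative, and $\XX_a$ is dual to $\XX_{s-a}$.

Over $C$, the group $A[p^\infty]$ has a slope filtration, which splits uniquely over the perfection of $C$ (\cite{OZ}). Its graded pieces become isomorphic to the $\XX_a$, compatibly with the polarization, on a pro-\'etale cover $\widetilde C\to C$. This cover is the Igusa tower (\cite{Man}, \cite{CO}). It is a torsor under the group $\Gamma$ of polarized automorphisms of $\XX$ over $k$.

Let $\Ucal$ be the affine group scheme of polarized automorphisms of $\XX$ that are the identity on the graded pieces. The polarized isomorphisms $\XX\to A[p^\infty]$ inducing the given isomorphisms on graded pieces form a scheme
\[
\Pcal\longrightarrow\widetilde C .
\]
It has a section over the perfection of $\widetilde C$, which is an fpqc cover because $C$ is smooth. Hence $\Pcal$ is a $\Ucal$-torsor.

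\section{Torsors under Tate modules}

\subsection{Tate modules}\label{tate}
In this section $G$ and $G'$ are connected $p$-divisible groups over an algebraically closed field $\kappa\supset k$. We write $\kappa[[G]]$ for the coordinate ring of the formal group $G$. Let $TG=\varprojlim G[p^n]$, an affine group scheme. For a $\kappa$-algebra $R$, put
\[
\widetilde G(R)=TG(R)[1/p]=\varprojlim_p G(R).
\]
The group $TG(R)$ is torsion free. As fpqc sheaves $TG/p^n=G[p^n]$, so homomorphisms $TG_R\to TG'_R$ are the same as homomorphisms $G_R\to G'_R$. For a nilpotent ideal $I\subset R$, one has (\cite[Prop.~3.1.3]{SW})
\begin{equation}\label{drinfeld}
\widetilde G(R)=\widetilde G(R/I).
\end{equation}

Let $\chi\colon Q_R\to Q'_R$ be a homomorphism between affine or $p$-divisible groups defined over $\kappa$. Expanding its equations in a $\kappa$-basis of $R$ defines a closed subgroup $\Ker_\kappa\chi\subset Q$. Its points with values in $R'$ are the points of $Q(R')$ killed by $\chi$ over $R'\otimes_\kappa R$.

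\begin{lemma}\label{closed}
Every closed subgroup of $TG$ is of the form $TG_1$, for a connected $p$-divisible group $G_1$ and a homomorphism $G_1\to G$ with finite kernel.
\end{lemma}

\begin{proof}
The Cartier dual of the subgroup is a quotient of $G^\vee$. Its contravariant Dieudonn\'e module is a submodule of that of $G^\vee$, hence is free of finite rank. So this quotient is $p$-divisible. Let $G_1$ be its dual.
\end{proof}

The \emph{perfect core} of a field $L$ is $\bigcap_nL^{p^n}$. It is algebraically closed if $L$ is separably closed.

\begin{lemma}\label{rigid}
Let $L$ be a field with perfect core $\kappa$. Then $\widetilde G(R\otimes_\kappa L)=\widetilde G(R)$ for every $\kappa$-algebra $R$.
\end{lemma}

\begin{proof}
Let $(x_m)\in TG(R\otimes_\kappa L)$. The map $[p^n]$ factors through the $n$-th Frobenius. So the coordinates of $x_m=[p^n]x_{m+n}$ lie in $R\otimes_\kappa L^{p^n}$. The intersection of these rings over all $n$ is $R$.
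\end{proof}

\subsection{Taylor expansions}\label{taylor}
Let $L\supset\kappa$ be a separably closed field with a finite $p$-basis $b_1,\dots,b_c$. Let $\Tcal$ be a $TG$-torsor over $L$. The scheme $\Tcal$ has a single point, whose residue field is purely inseparable over $L$.

For a $\kappa$-embedding $\sigma\colon L\to\Omega'$ into an algebraically closed field, put
\[
\Ocal_\sigma=\varprojlim_n\ \Omega'\otimes_{\sigma,L^{p^n}}L=\Omega'[[x_1,\dots,x_c]],\qquad x_i=1\otimes b_i-\sigma(b_i)\otimes1 .
\]
The second factor gives a homomorphism $L\to\Ocal_\sigma$. It is the only lift of $\sigma$ sending each $b_i$ to $\sigma(b_i)+x_i$. The $b_i$ form a $p$-basis of $\Frac\Ocal_\sigma$, which is therefore separable over $L$.

A $TG$-torsor is the same as an extension of $\QQ_p/\ZZ_p$ by $G$. Over a complete noetherian local $\kappa$-algebra with algebraically closed residue field, it is the torsor of $p$-power roots of a unique point of the formal group $G$. This is the usual Serre--Tate construction: modulo a power of the maximal ideal, lift the point $p^{-n}$ from the residue field and multiply it by $p^n$, for $n$ large (compare \cite[Appendix]{Mes}). Thus $\Tcal$ defines a point
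\[
\theta_\sigma\in G(\Ocal_\sigma).
\]
Let $\Omega$ be the algebraic closure of $L$. For the inclusion $L\subset\Omega$ we simply write $\Ocal$ and $\theta$. If $\tau\colon\Omega\to\Omega'$ extends $\sigma$, then $\theta_\sigma$ is obtained by applying $\tau$ to the coefficients of $\theta$.

Now let $R=\Omega[[t_1,\dots,t_a]]$, and let $u\colon\Ocal\to R$ be a local $\Omega$-homomorphism, viewed as a vector of $c$ power series. Let $\Omega_u$ be an algebraic closure of $\Frac R$, and let $\sigma_u$ be the composite $L\to\Ocal\to\Omega_u$.

\begin{lemma}\label{recenter}
One has $\theta_{\sigma_u}(x)=\theta(u+x)-\theta(u)$, the difference being taken in $G$.
\end{lemma}

\begin{proof}
By uniqueness, $L\to\Ocal_{\sigma_u}$ is the composite $L\to\Ocal\to R[[x]]\to\Omega_u[[x]]$, where the middle map is $x\mapsto u+x$. Over $R[[x]]$, the torsor $\Tcal$ is the sum of the torsors of roots of $\theta(u)$ and of $\theta(u+x)-\theta(u)$. The first comes from $R$, so it becomes trivial over $\Omega_u$.
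\end{proof}

\begin{lemma}\label{factor}
Let $\Sigma\subset G$ be a $p$-divisible subgroup. The pushout of $\Tcal$ to $T(G/\Sigma)$ is trivial if and only if $\theta$ factors through $\Sigma$.
\end{lemma}

\begin{proof}
The second condition says that the pushout is trivial over $\Ocal$. In that case its residue field embeds in $\Frac\Ocal$. This residue field is then both separable and purely inseparable over $L$, so it equals $L$. The converse is clear.
\end{proof}

A reduced closed formal subgroup of $G$ is $p$-divisible, and $\Ocal$ is reduced. So the smallest closed formal subgroup over $\kappa$ through which $\theta$ factors is a $p$-divisible subgroup $\Sigma(\Tcal)$.

\begin{definition}
The torsor $\Tcal$ is \emph{nondegenerate} if $\Sigma(\Tcal)=G$.
\end{definition}

This property is unaffected by pushout along an isogeny.

\subsection{The commutative case}

\begin{proposition}\label{ax}
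Let $\Tcal=\Spec\Lambda$ be a nondegenerate $TG$-torsor over $L$, and let $L'$ be the residue field of $\Lambda$. Assume that the perfect core of $L'$ is $\kappa$. Then the maximal ideal of $\Lambda$ is nilpotent, and
\[
\pdeg L'=\pdeg L-\dim G.
\]
\end{proposition}

\begin{proof}
Let $I_\sigma$ be the kernel of $\theta_\sigma^*\colon\Omega'[[G]]\to\Ocal_\sigma$, and let $I$ be the kernel of $\theta^*$. These are continuous maps of linearly compact vector spaces, so their kernels commute with extension of scalars. Hence $I_\sigma=\tau(I)\Omega'[[G]]$ whenever $\tau$ extends $\sigma$. By Lemma~\ref{recenter}, for every $u$ one has
\begin{equation}\label{translate}
\phi\in I\quad\Longrightarrow\quad\phi(\theta(u)+y)\in I_{\sigma_u},
\end{equation}
where $y$ is the variable on $G$.

\emph{Step 1: $I$ is defined over $\kappa$.} Take $R=\varprojlim\Omega\otimes_{L'^{p^n}}L'$, and let $u\colon\Ocal\to R$ be the natural map. The torsor $\Tcal$ is trivial over $L'$, so $\theta(u)=0$. Let $\tau\colon\Omega\to\Omega_u$ extend $\sigma_u$. By \eqref{translate},
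\[
I\,\Omega_u[[G]]\subset\tau(I)\,\Omega_u[[G]].
\]
Modulo each power $\mfr^N$ of the maximal ideal the two sides have the same dimension, so they are equal. The image of $I$ modulo $\mfr^N$ is an $\Omega$-point of a Grassmannian over $\kappa$. We have just shown that its affine coordinates $\alpha$ satisfy $\tau(\alpha)=\alpha$. Some power $\beta=\alpha^{p^e}$ lies in $L$, and it satisfies $1\otimes\beta=\beta\otimes1$ in $\Omega\otimes_{L'^{p^n}}L'$ for all $n$. Hence $\beta\in\bigcap_nL'^{p^n}=\kappa$, and so $\alpha\in\kappa$.

Consequently there is a prime ideal $I_0\subset\kappa[[G]]$ that generates every $I_\sigma$.

\emph{Step 2: $I=0$.} Let $\Sigma\subset G$ be the formal subscheme defined by $I_0$. Apply \eqref{translate} to the identity map $u$ of $\Ocal$. For $\phi\in I_0$, it shows that $\phi(\theta+y)$ is zero in $\Ocal\otimes_\kappa\kappa[[G]]/(I_0+\mfr^N)$ for all $N$. Since $\kappa[[G]]/I_0$ embeds in $\Ocal$, the series $\phi(y'+y)$ vanishes on $\Sigma\times\Sigma$. So $\Sigma$ is stable under addition. It is then also stable under $-1=\lim(p^n-1)$, hence is a subgroup. Nondegeneracy gives $\Sigma=G$.

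\emph{Step 3: the fiber $\theta^{-1}(0)$ has dimension $c-\dim G$.} Let $\delta$ be its dimension. This is also the dimension of $\theta_\sigma^{-1}(0)$ for every $\sigma$. Choose linear forms $w_1,\dots,w_\delta$ in the $x_i$ that form a system of parameters on $\theta^{-1}(0)$. Let $u$ be the quotient map $\Ocal\to R=\Ocal/(w)$. Then $\theta(u)^*\colon\Omega[[G]]\to R$ is finite, and $\dim R=c-\delta$.

Let $B$ be the quotient of $R[[x]]$ defined by the equation $\theta(u+x)=\theta(u)$. By Lemma~\ref{recenter}, the completed local ring of $B$ at the prime $(x)$ has dimension $\delta$. As $B/(x)=R$, we get $\dim B\geq c$. The map $\Ocal\to B$ given by $x\mapsto u+x$ is finite, because $\theta(u)^*$ is. It is therefore injective. By Step~2, the composite $\Omega[[G]]\to\Ocal\to B$ is injective too. This composite factors through $\theta(u)^*$. So $\theta(u)^*$ is finite and injective, and $c-\delta=\dim G$.

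\emph{Step 4: conclusion.} The ring $\Ocal$ is now a finite extension of $\Omega[[G]][[w]]$. Let $E$ and $E_0$ be their respective fraction fields. Consider
\[
E_\infty=\varinjlim_n\ E_0\otimes_{\Omega[[G]],[p^n]}\Omega[[G]].
\]
Each term is the fraction field of a power series ring in $w$ and in coordinates on $G$. These coordinates become $p$-th powers in the next term. So $E_\infty$ is a field with $p$-basis $w_1,\dots,w_\delta$.

By the definition of $\theta$, one has $\Lambda\otimes_LE=E\otimes_{E_0}E_\infty$. This is a finite local $E_\infty$-algebra. Hence the maximal ideal of $\Lambda$ is nilpotent. Moreover the field $L'\otimes_LE$ is finite over $E_\infty$, so it has $p$-degree $\delta$. Since $L$ and $E$ have a common $p$-basis, so do $L'$ and $L'\otimes_LE$. Thus $\pdeg L'=\delta$.
\end{proof}

\subsection{Characters}
We will need nondegeneracy in a form that allows non-reduced parameters.

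\begin{lemma}\label{characters}
Let $\Tcal$ be nondegenerate, let $R$ be a $\kappa$-algebra, and let $\chi\colon G_R\to G'_R$ be a homomorphism. If the pushout of $\Tcal$ along $\chi$ is trivial over $L\otimes_\kappa R$, then $\chi=0$.
\end{lemma}

\begin{proof}
Let $\Ocal_N=\Ocal/(x)^N$. The torsor of roots of $\chi(\theta)\in G'(\Ocal_N\otimes_\kappa R)$ is trivial. So $\chi(\theta)$ comes from $\widetilde G'(\Ocal_N\otimes_\kappa R)$, which equals $\widetilde G'(\Omega\otimes_\kappa R)$ by \eqref{drinfeld}. Hence $\chi(\theta)$ equals its value at $x=0$, which is zero. Thus $\theta$ factors through $\Ker_\kappa\chi$, and this subgroup must be all of $G$.
\end{proof}

\section{The unipotent group}

\subsection{Commutators}\label{comm}
We return to the notation of \S\ref{slope}. For $a<b$, the sheaf $\underline{\Hom}(\XX_a,\XX_b)$ is the Tate module of a connected $p$-divisible group. The rational Dieudonn\'e module of this group is $\Hom(N_a,N_b)$, where $N_a$ is the rational covariant Dieudonn\'e module of $\XX_a$. See \cite[\S4.1]{CS}.

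Let $*$ denote the adjoint with respect to the polarization. For $i\geq1$ put
\[
\ufr_i=\Bigl\{x\in\bigoplus_{b-a=i}\underline{\Hom}(\XX_a,\XX_b)\ :\ x+x^*=0\Bigr\}=TH_i,
\]
where $H_i$ is a connected $p$-divisible group. The adjoint exchanges the positions $(a,b)$ and $(s-b,s-a)$. Let $\ufr_{ab}\subset\ufr_{b-a}$ be the part supported in these positions. Then $\ufr_i$ is the sum of the $\ufr_{ab}$ with $b-a=i$ and $a+b\leq s$.

Let $M\subset\Sp(\bigoplus N_a)$ be the Levi subgroup preserving each $N_a$. The group $\Gamma$ is open in the group of $\QQ_p$-points of a form of $M$, so it is Zariski dense in $M$. The rational Dieudonn\'e module $\gfr_{ab}$ attached to $\ufr_{ab}$ is $\Hom(N_a,N_b)$ if $a+b<s$, and $\mathrm{Sym}^2N_b$ if $a+b=s$, up to twist. These are nonzero, irreducible and pairwise non-isomorphic representations of $M$.

Let $\Ucal^{(i)}\subset\Ucal$ be the subgroup of those $u$ for which $u-1$ has no entry in positions $(a,b)$ with $b-a<i$. This is a finite central series, and $\Ucal^{(i)}/\Ucal^{(i+1)}$ is a closed subgroup of $\ufr_i$. Put $N=s!$. For a point $x$ of $\ufr_i$, the finite sum $\exp(Nx)$ lies in $\Ucal^{(i)}$ and has image $Nx$ in $\ufr_i$. In particular $\Ucal/\Ucal^{(2)}$ is the Tate module of a group isogenous to $H_1$, by Lemma~\ref{closed}.

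\begin{lemma}\label{derived}
Let $R$ be a $\kappa$-algebra. Every homomorphism $\chi\colon\Ucal_R\to TG'_R$ vanishes on $\Ucal^{(2)}$.
\end{lemma}

\begin{proof}
We first show that for $i\geq2$, the closed subgroup $Q$ generated by the brackets $[\ufr_{i-1},\ufr_1]$ contains $p^e\ufr_i$ for some $e$. The subgroup $Q$ is $\Gamma$-stable. By Lemma~\ref{closed} and the description of the $\gfr_{ab}$, it is enough to show that $Q$ has nonzero projection to each $\ufr_{ab}$ with $b-a=i$ and $a+b\leq s$.

Let $x$ and $y$ be the universal points of $\ufr_{a,a+1}$ and $\ufr_{a+1,b}$. Denote by $x_0\colon\XX_a\to\XX_{a+1}$ and $y_0\colon\XX_{a+1}\to\XX_b$ their entries. Here $x_0$ is an arbitrary homomorphism, because $2a+2\leq s$. So is $y_0$, except that $y_0^*=-y_0$ when $a+b+1=s$. The entry of $yx-xy$ in position $(a,b)$ is
\[
y_0x_0\quad\text{if }a+b<s,\qquad\qquad y_0x_0-(y_0x_0)^*\quad\text{if }a+b=s.
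\]
The subgroup $\Ker_\kappa y_0$ of the isoclinic group $\XX_{a+1}$ is proper and stable under $\Aut(\XX_{a+1})$. Hence it is finite. As $x_0\neq0$, it follows that $y_0x_0\neq0$. This settles the case $a+b<s$. If $a+b=s$, the closed subgroup generated by the products $y_0x_0$ is nonzero and stable under $\Aut(\XX_a)\times\Aut(\XX_b)$. It therefore contains a nonzero multiple of $\underline{\Hom}(\XX_a,\XX_b)$. Its image under $1-*$ is nonzero, because $\gfr_{ab}\neq0$.

Now argue by descending induction on $i\geq2$, assuming that $\chi$ vanishes on $\Ucal^{(i+1)}$. The subgroup $\Ker_\kappa\chi$ contains the commutators of the elements $\exp(Ny)$ and $\exp(Nx)$, for $y$ in $\ufr_{i-1}$ and $x$ in $\ufr_1$. Their images in $\ufr_i$ are the $N^2[y,x]$. So a power of $p$ kills the restriction of $\chi$ to $\Ucal^{(i)}$. This restriction is zero, as $TG'$ is torsion free.
\end{proof}

\subsection{Monodromy}
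Let $Z\subset C_\kappa$ be an irreducible subvariety and $L=\kappa(Z)^{\sep}$. Choose a lift of $\Spec L\to C$ to $\widetilde C$. It defines a $\Ucal$-torsor $\Pcal_L$. Let $\Tcal_Z$ be its pushout to $\ufr_1=TH_1$. Changing the lift twists $\Tcal_Z$ by an element of $\Gamma$.

\begin{lemma}\label{parabolic}
Suppose that $\kappa=k$, that $Z$ is smooth, and that the $\ell$-adic monodromy group of $Z$ is open in $\Sp_{2g}(\ZZ_\ell)$. Then $\Tcal_Z$ is nondegenerate.
\end{lemma}

\begin{proof}
We use two theorems of D'Addezio. The identity component of the geometric monodromy group is the same for $\ell$-adic and for overconvergent coefficients (\cite{DA20}). So the overconvergent isocrystal of $A$ on $Z$ has monodromy group $\Sp_{2g}$. Next, the monodromy group of the underlying convergent isocrystal is the stabilizer of the slope filtration in the overconvergent group (\cite[Th.~1.1.1]{DA23}). Here it is a parabolic subgroup of $\Sp_{2g}$ with Levi quotient $M$.

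The subgroup $\Sigma(\Tcal_Z)\subset H_1$ is stable under the image of $\pi_1(Z)$ in $\Gamma$. So its Dieudonn\'e module defines a subisocrystal of the isocrystal attached to the representation $\bigoplus_a\gfr_{a,a+1}$. It is therefore $M$-stable, hence a sum of some of the $\gfr_{a,a+1}$.

Suppose that $\Sigma(\Tcal_Z)\neq H_1$. Then, by Lemma~\ref{factor}, the pushout of $\Tcal_Z$ to $\underline{\Hom}(\XX_a,\XX_{a+1})$ is trivial for some $a$. This pushout is the torsor of splittings of the subquotient of $A[p^\infty]$ with graded pieces $\XX_a$ and $\XX_{a+1}$. Thus the unique splitting of this subquotient over the perfection of $Z$ is defined over $L$. By normality it is defined over $Z$. But the corresponding representation of the parabolic subgroup does not split, since $\gfr_{a,a+1}\neq0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{generic}
If $Z\subset C_\kappa$ is generic and $\dim Z>0$, then $\Tcal_Z$ is nondegenerate.
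\end{proposition}

\begin{proof}
After shrinking $Z$, we can spread it out to a locally closed subvariety $\Zcal\subset C\times B$, where $B$ is a smooth $k$-variety with $k(B)\subset\kappa$. We may assume that $\Zcal\to B$ is smooth with geometrically connected fibers. Since $Z$ is generic, $\Zcal$ dominates $C$. So the $\ell$-adic monodromy group of $\Zcal$ is open in $\Sp_{2g}(\ZZ_\ell)$. That of $Z$ is a closed normal subgroup of it, hence is finite or open.

Suppose that it is finite. Then, over a finite extension of $\kappa(Z)$, there is an isogeny to $A$ from a constant abelian variety $A_0$ (\cite[Th.~2.1]{Oo74}). The induced polarization of $A_0$ is constant. Isogenies $A_0[p^\infty]\to\XX_\kappa$ of bounded degree have only finitely many possible kernels, because the homomorphisms between these groups form a finite $\ZZ_p$-module. As $Z$ lies in $C_\kappa$, it is finite, contrary to our hypothesis.

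So the monodromy group of $Z$ is open. A closed subgroup of $\Sp_{2g}(\ZZ_\ell)$ is open as soon as, for one $n\geq2$, its image modulo $\ell^{n+1}$ contains all elements that are trivial modulo $\ell^n$. This is a constructible condition on the fibers. Hence some closed fiber $\Zcal_b$ has open monodromy.

Suppose now that the pushout of $\Tcal_Z$ to $T(H_1/\Sigma)$ is trivial, for a proper $p$-divisible subgroup $\Sigma$. By the Dieudonn\'e--Manin theorem, $\Sigma$ is defined over $k$. Let $\overline B$ be the normalization of $B$ in the algebraic closure of $k(B)$ in $\kappa$. Let $\Zcal'$ be the connected component of $\widetilde C\times_C\Zcal\times_B\overline B$ containing our $L$-point. It is a normal pro-\'etale cover of $\Zcal\times_B\overline B$, and $L$ is separable over its function field.

The pushout of $\Pcal$ to $T(H_1/\Sigma)$ has a unique section over the perfection of $\Zcal'$. This section is defined over $L$, hence over the function field of $\Zcal'$, hence over $\Zcal'$. Restricting it to a fiber above $b$, we find that $\Tcal_{\Zcal_b}$ is degenerate. This contradicts Lemma~\ref{parabolic}.
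\end{proof}

\section{Torsion points}

\subsection{Full subgroups}\label{full}
Let $Z\subset C_\kappa$ be generic of positive dimension, and let $L=\kappa(Z)^{\sep}$. We regard $\Pcal_L$ as an affine $\kappa$-scheme with a right action of $\Ucal$.

Let $U\subset\Ucal$ be a closed subgroup, $R$ a $\kappa$-algebra, and $G'$ a connected $p$-divisible group over $\kappa$. A morphism $\varphi\colon\Pcal_L\times_\kappa\Spec R\to\widetilde G'$ is a \emph{$U$-eigenfunction} if there is a homomorphism $\chi\colon U_R\to\widetilde G'_R$ such that
\[
\varphi(xu)=\varphi(x)+\chi(u)
\]
on points with values in any $R$-algebra. We call $\chi$ the character of $\varphi$.

\begin{definition}
The subgroup $U$ is \emph{full} if every $U$-eigenfunction has character zero, for all $R$ and all $G'$.
\end{definition}

\begin{lemma}\label{start}
The group $\Ucal$ is full.
\end{lemma}

\begin{proof}
After multiplying by a power of $p$, we may assume that $\varphi$ and $\chi$ take values in $TG'$. By Lemma~\ref{derived}, the character $\chi$ factors through $\Ucal/\Ucal^{(2)}$. So $\varphi$ descends to $\Pcal_L/\Ucal^{(2)}$, and it trivializes the pushout of this torsor along $\chi$. The torsor is nondegenerate by Proposition~\ref{generic}. Lemma~\ref{characters} gives $\chi=0$.
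\end{proof}

The next lemma is a substitute for the exact sequence of fundamental groups attached to a connected Galois cover.

\begin{lemma}\label{exact}
Let $U$ be full, and let $U'$ be a closed normal subgroup of $U$. Assume that $\Pcal_L/U'=\Spec\Lambda$, where $\Lambda$ is a local ring with nilpotent maximal ideal whose residue field has perfect core $\kappa$. Then $U'$ is full.
\end{lemma}

\begin{proof}
Suppose that $\varphi$ is a $U'$-eigenfunction with character $\chi\neq0$. Let $u$ be a point of $U$ over an $R$-algebra $R'$. Then
\[
\Delta_u\varphi(x)=\varphi(xu)-\varphi(x)
\]
is a $U'$-eigenfunction over $R'$, with character $n\mapsto\chi(n^{-1}u^{-1}nu)$. The group $\Ucal$ is nilpotent, so any $s$ successive operations of this kind give the character zero. Choose a longest sequence of operations that gives a nonzero character, and replace $\varphi$ and $R$ by the result. Then $\chi$ is still nonzero, and every $\Delta_u\varphi$ is $U'$-invariant.

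Hence $\Delta_u\varphi$ descends to an element of $\widetilde G'(R'\otimes_\kappa\Lambda)$. By \eqref{drinfeld} and Lemma~\ref{rigid}, this group is $\widetilde G'(R')$. So $\Delta_u\varphi$ is a constant $\chi'(u)$. It follows that $\varphi$ is a $U$-eigenfunction whose character $\chi'$ extends $\chi$. This contradicts the fullness of $U$.
\end{proof}

\subsection{A chain of stabilizers}\label{chain}
Let $v_1,\dots,v_r$ be linearly independent elements of $T_p\XX_0(k)\simeq\ZZ_p^f$. For $1\leq i\leq r$ and $0\leq a\leq s$, let $U_{i,a}\subset\Ucal$ be the subgroup that fixes $v_1,\dots,v_{i-1}$ and fixes $v_i$ modulo $\bigoplus_{b>a}T\XX_b$. Thus $U_{1,0}=\Ucal$ and $U_{i,s}=U_{i+1,0}$. The last group $U_{r,s}$ is the stabilizer of all the $v_i$.

For $a\geq1$, the component of $(u-1)v_i$ in $T\XX_a$ defines a homomorphism $U_{i,a-1}\to T\XX_a$ with kernel $U_{i,a}$. By Lemma~\ref{closed},
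\[
U_{i,a-1}/U_{i,a}=TG_{i,a}
\]
for a connected $p$-divisible group $G_{i,a}$.

\begin{lemma}\label{count}
One has $\sum_{i,a}\dim G_{i,a}\geq c_r$.
\end{lemma}

\begin{proof}
Fix $i$. Choose a homomorphism $l\colon\XX_0\to\QQ_p/\ZZ_p$ that kills $v_1,\dots,v_{i-1}$ but not $v_i$. Let $1\leq a<s$, and let $y$ be a point of $T\XX_a=\underline{\Hom}(\QQ_p/\ZZ_p,\XX_a)$. Put $x=yl-(yl)^*$. The second term vanishes on $\XX_0$. So $\exp(Nx)$ lies in $U_{i,a-1}$ and has image $Nl(v_i)y$ in $T\XX_a$. Hence $\dim G_{i,a}=\dim\XX_a$. These dimensions add up to $g-f$.

For $a=s$, the subgroup $1+\ufr_s$ of $\Ucal$ is the group of symmetric $f\times f$ matrices with entries in $T\mu_{p^\infty}$. Evaluation at $v_i$ has rank $f-i+1$ on the symmetric matrices that kill $v_1,\dots,v_{i-1}$. So $\dim G_{i,s}\geq f-i+1$. The total contribution of $i$ is at least $g-i+1$.
\end{proof}

\subsection{Degree of imperfection}

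\begin{theorem}\label{torsion}
Let $Z\subset C_\kappa$ be generic and $L=\kappa(Z)^{\sep}$. Let $P_1,\dots,P_r\in T_pA(\overline L)$ be linearly independent, with $r\geq1$, and let $F=L(P_1,\dots,P_r)$. Then
\[
\pdeg F\leq\max(\dim Z-c_r,\,0).
\]
\end{theorem}

\begin{proof}
We may assume that $F$ is not perfect. Replace $\kappa$ by the perfect core of $F$, and replace $Z$ by the Zariski closure over this new field of the given $F$-point of $C$. The new $Z$ is generic, its dimension is no larger, and $F$ is unchanged. Moreover $\dim Z>0$, since $F$ is imperfect. So we may assume that the perfect core of $F$ is $\kappa$, and \S\ref{full} applies.

The unique $\overline L$-point of $\Pcal_L$ identifies the $P_i$ with linearly independent elements $v_i\in T_p\XX_0(k)$. Renumber the chain of \S\ref{chain} as
\[
\Ucal=U_0\supset U_1\supset\dots\supset U_n,\qquad U_{j-1}/U_j=TG_j .
\]
Each $\Pcal_L/U_j$ is a $TG_j$-torsor over $\Pcal_L/U_{j-1}$. It is therefore the spectrum of a ring $\Lambda_j$ with a single prime ideal. Let $L_j\subset\overline L$ be its residue field.

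The map $x\mapsto(xv_1,\dots,xv_r)$ is a monomorphism from $\Pcal_L/U_n$ to the $r$-th power of the $L$-scheme $\varprojlim A[p^m]$. The image of the $\overline L$-point is $(P_1,\dots,P_r)$, which is defined over $F$. By descent, the $\overline L$-point itself is defined over $F$. Hence every $L_j$ lies in $F$, and so has perfect core $\kappa$.

We prove by induction on $j$ that $U_j$ is full, that the maximal ideal of $\Lambda_j$ is nilpotent, and that
\[
\pdeg L_j=\dim Z-\dim G_1-\dots-\dim G_j.
\]
For $j=0$ this is Lemma~\ref{start}. Assume it for $j-1$, and consider the $TG_j$-torsor
\[
\Tcal_j=\Spec(\Lambda_j\otimes_{\Lambda_{j-1}}L_{j-1})
\]
over $L_{j-1}$. We claim that it is nondegenerate. If not, there is a nonzero homomorphism $\psi\colon G_j\to G'$ and a $\psi$-equivariant morphism $\Tcal_j\to\widetilde G'$. By \eqref{drinfeld} this morphism extends uniquely to $\Spec\Lambda_j$, and the extension is again equivariant. Its pullback to $\Pcal_L$ is a $U_{j-1}$-eigenfunction with nonzero character, which is impossible.

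Proposition~\ref{ax} now applies to $\Tcal_j$. It gives the formula for $\pdeg L_j$. Together with the induction hypothesis, it also shows that the maximal ideal of $\Lambda_j$ is nilpotent. Then $U_j$ is full by Lemma~\ref{exact}, and the induction is complete.

By Lemma~\ref{count}, we get $\pdeg L_n\leq\dim Z-c_r$. Finally $F$ is algebraic over $L_n$, so $\pdeg F\leq\pdeg L_n$.
\end{proof}

\section{Complete subvarieties}

\subsection{Main result}
We use the notation of \S\ref{product}.

\begin{theorem}\label{main}
Let $S$ be a foliated subvariety with generic Newton polygon $\xi$ of $p$-rank $f$, and let $1\leq r\leq f$. Then $m_r(S)=c_r-1+i(S)$.

Every subvariety attaining this maximum is the closure of $\Phi(Y\times J'_\kappa)$, for some $Y\subset D_\kappa$ of dimension $c_r-1$ and some $J'\subset J$ of dimension $i(S)$.
\end{theorem}

We first prove the lower and the upper bound for the closure $\overline C$ of the leaf of \S\ref{slope}. The general case then follows from the product structure.

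\subsection{The lower bound for a leaf}
Embed $C^*$ in a projective space over $k$. Intersect it with $\dim C-c_r+1$ hyperplanes whose coefficients are algebraically independent over $k$. By Lemma~\ref{boundary}, the intersection misses $\partial_r$. It is non-empty of pure dimension $c_r-1$. It meets each proper closed $k$-subvariety of $C^*$ in smaller dimension, so its components are generic. Hence $m_r(\overline C)\geq c_r-1$.

\subsection{The upper bound for a leaf}
Suppose that $m_r(\overline C)\geq c_r$. Cutting with generic hyperplanes, we obtain a generic subvariety of dimension exactly $c_r$ whose closure misses $\partial_r$. Spread out this closure. We get a $k$-variety $B$ and an irreducible closed subvariety $\Zcal\subset C\times B$ dominating both factors. After shrinking $B$, each fiber $\Zcal_b$ has pure dimension $c_r$, and its closure misses $\partial_r$.

Call a point of $C(k)$ \emph{split} if it is related by a polarized prime-to-$p$ isogeny to a point of $\Acal_r^{\mathrm{ord}}\times C_r$. Split points exist, and their set is stable under Hecke correspondences. So they are dense in $C$ by \S\ref{product}(3). The next lemma adapts the observation of \cite{GMST} recalled in the introduction.

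\begin{lemma}\label{curve}
Let $(z,b)\in\Zcal(k)$ with $z$ split. There is an irreducible curve $X\subset\Zcal_b$ through $z$ such that $T_pA(k(X)^{\sep})$ contains $r$ elements whose images in $A[p]$ are linearly independent over $\FF_p$.
\end{lemma}

\begin{proof}
A prime-to-$p$ Hecke correspondence gives a finite \'etale cover $Y$ of $\Acal_r^{\mathrm{ord}}\times C_r$ and a quasi-finite morphism $Y\to C$ whose image contains $z$. By \eqref{dimCj},
\[
\dim Y=\dim C-c_r+\dim\Acal_r.
\]
Let $W$ be an irreducible component of $\Zcal_b\times_CY$ through a point $w$ above $z$. Since $C$ is smooth,
\[
\dim W\geq c_r+\dim Y-\dim C=\dim\Acal_r.
\]
If $W$ dominated $\Acal_r$, then \S\ref{toric} would give $t(W)\geq r$. This is impossible, as the closure of $\Zcal_b$ misses $\partial_r$. So the fiber of $W\to\Acal_r$ through $w$ contains an irreducible curve through $w$. Let $X$ be the closure of its image in $\Zcal_b$.

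Over $\overline{k(X)}$ there is a homomorphism $A_0\to A$ with kernel of order prime to $p$, where $A_0$ is an ordinary abelian variety of dimension $r$ over $k$. Every homomorphism of abelian varieties is defined over the separable closure. The image of a basis of $T_pA_0(k)$ has the required property.
\end{proof}

Let $\Spec R$ be a non-empty affine open subset of $\Zcal$. The ring $R$ is countable; let $h_1,h_2,\dots$ be its nonzero elements. Since $\Zcal$ dominates $C$, for each $n$ there is a point $(z_n,b_n)\in\Spec R$ with $z_n$ split at which $h_1\cdots h_n$ does not vanish. Let $X_n$ be the curve given by Lemma~\ref{curve}. Choose a non-principal ultrafilter on the positive integers, and form the corresponding ultraproducts
\[
\kappa=\Bigl(\prod_nk\Bigr)\Big/\!\sim\quad\subset\quad F=\Bigl(\prod_nk(X_n)^{\sep}\Bigr)\Big/\!\sim .
\]
The field $\kappa$ is algebraically closed, and $F$ is separably closed. Restriction to the curves $X_n\times\{b_n\}$ defines a homomorphism $R\to F$. It is injective by the choice of the points. So we get an embedding $k(\Zcal)\subset F$, which has the following properties.

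\begin{enumerate}[(i)]
\item One has $k(B)\subset\kappa$, because each curve lies in a fiber over $B$.
\item One has $k(\Zcal)\not\subset F^p$. Indeed, fix finitely many generators of the $k$-algebra $R$. For each $n$ they generate the field $k(X_n)$, so one of them is not a $p$-th power in $k(X_n)^{\sep}$. Some generator has this property for a set of $n$ belonging to the ultrafilter.
\item The module $T_pA(F)$ contains linearly independent elements $P_1,\dots,P_r$. They are obtained by taking ultraproducts, in each $A[p^m]$, of the points of Lemma~\ref{curve}.
\end{enumerate}

Let $Z\subset C_\kappa$ be the Zariski closure of the resulting $F$-point of $C$. It is generic. By (i), its function field is the compositum $\kappa\cdot k(\Zcal)$, and $\dim Z\leq c_r$. Let $L$ be the separable closure of $\kappa(Z)$ in $F$. By (iii) and Theorem~\ref{torsion}, the subfield $L(P_1,\dots,P_r)$ of $F$ is perfect. It contains $k(\Zcal)$, which contradicts (ii). This proves that
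\begin{equation}\label{leafcase}
m_r(\overline C)=c_r-1.
\end{equation}

\subsection{The general case}
Choose $y_0\in J(k)$ such that $\Phi(D\times\{y_0\})=C$. This gives a finite surjective morphism $\pi\colon D\to C$. The abelian scheme $\Phi^*A$ is isogenous to the pullback of $\pi^*A$. Since $S$ is foliated, the irreducible components of $\Phi^{-1}(S)$ are of the form $D\times J'$. Those that dominate $S$ satisfy $\dim J'=i(S)$.

Let $Z\subset S_\kappa$ be a generic closed subvariety with $t(Z)<r$. Choose a component $Z'$ of $\Phi^{-1}(Z)$ dominating $Z$. The closure of $Z'$ over $k$ is finite and surjective over $S\cap W_\xi$, so it is one of the dominant components $D\times J'$. Let $Y\subset D_\kappa$ be the closure of the projection of $Z'$. Then $\pi(Y)$ is generic in $C_\kappa$. By isogeny invariance, $t(\pi(Y))=t(Z)<r$. Hence \eqref{leafcase} gives
\[
\dim Z\leq\dim Y+\dim J'\leq c_r-1+i(S).
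\]
If equality holds, then $Z'=Y\times J'_\kappa$ and $\dim Y=c_r-1$.

Conversely, let $Z_0\subset C_\kappa$ be generic of dimension $c_r-1$ with $t(Z_0)<r$. Let $Y$ be a component of $\pi^{-1}(Z_0)$ dominating $Z_0$, and let $D\times J'$ be a component of $\Phi^{-1}(S)$ dominating $S$. The closure $Z$ of $\Phi(Y\times J'_\kappa)$ is generic in $S_\kappa$ and has dimension $c_r-1+i(S)$. It satisfies $t(Z)=t(Z_0)<r$. This completes the proof of Theorem~\ref{main}. \qed

\subsection{Calculation of $m_1$}\label{calc}
We prove Corollaries~1 and~2.

\medskip\noindent\textbf{The $p$-rank strata.}
Let $f\geq1$ and $h=g-f$. The variety $V_f$ has codimension $h$. It is the closure of $W_\xi$ for the lowest polygon $\xi$ of $p$-rank $f$ (\cite{Oo01}). If $h\leq1$, then $d(\xi)=\dim V_f$, so $i(V_f)=0$. If $h\geq2$, the slopes of $\xi$ other than $0$ and $1$ are $1/h$ and $1-1/h$, each taken $h$ times. Then
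\[
d(\xi)=\frac{g(g+1)}2-(h+1),
\]
so $i(V_f)=1$. Corollary~1 follows from Theorem~\ref{main}.

\medskip\noindent\textbf{The largest value.}
A foliated subvariety $S$ with generic polygon $\xi$ satisfies $i(S)\leq i(\overline W_\xi)$. Any two comparable symmetric polygons are joined by a chain in which $\dim W_\xi$ drops by one at each step (\cite{Oo01}). If $\xi(j)=\lambda_1+\dots+\lambda_j$, then
\[
d(\xi)=\sum_{j=1}^g\bigl(j-2\xi(j)\bigr).
\]
This integer drops by at least one at each step. Hence $i(\overline W_\xi)$ does not decrease when $\xi$ specializes.

The most special polygon of positive $p$-rank has slopes $(0,\frac12,\dots,\frac12,1)$. The \'etale and multiplicative parts contribute no moduli of isogenies. So its isogeny leaves have the dimension of the supersingular locus of $\Acal_{g-1}$, namely $\lfloor(g-1)^2/4\rfloor$ (\cite{LO}). The maximum of $m_1(S)$ over all foliated $S\not\subset V_0$ is therefore
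\[
g-1+\Bigl\lfloor\frac{(g-1)^2}4\Bigr\rfloor=\Bigl\lfloor\frac{(g+1)^2}4\Bigr\rfloor-1 .
\]
This is Corollary~2. This number equals $\dim V_0$ for $g\leq3$, and is strictly smaller for every $g\geq4$.

\end{document}
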